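\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\g}[2]{\langle #1,#2\rangle}
\newcommand{\nb}{\overline{\nabla}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}\,}

\begin{document}

\title[Maximal foliations and a Calabi-Bernstein theorem]
{Maximal foliations and a Calabi-Bernstein theorem in spacetimes without symmetries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove existence and uniqueness theorems for entire maximal hypersurfaces, assuming no symmetry, no barriers and no asymptotic structure. Let $V$ be a globally hyperbolic spacetime of dimension at least three, with non-compact Cauchy hypersurfaces, which obeys the timelike convergence condition and contains no null line. We show that $V$ is foliated by entire spacelike hypersurfaces of constant mean curvature, and that all the leaves are maximal if $V$ is timelike geodesically complete. In a null geodesically complete spacetime null lines may be allowed, at the price of totally geodesic null leaves, and an example shows that such leaves cannot be avoided. In dimension three we prove a Calabi-Bernstein theorem for every globally hyperbolic spacetime with non-negative curvature: two distinct complete achronal maximal surfaces can meet only if both are flat and totally geodesic. Together, these results give conditions under which exactly one entire maximal surface passes through each point.
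\end{abstract}

\maketitle

\section{Introduction}

A spacelike hypersurface of a Lorentzian manifold is called \textit{maximal} when its mean curvature vanishes. Foliations by maximal hypersurfaces, or by hypersurfaces of constant mean curvature, are among the basic time gauges of General Relativity. It is therefore important to know which spacetimes admit them, and to what extent they are unique.

The model result is the Calabi-Bernstein theorem of Calabi \cite{Ca} and Cheng and Yau \cite{CY}: every entire maximal hypersurface of the Lorentz-Minkowski space is a hyperplane. Albujer and Al\'\i as \cite{AA} found that curvature makes the answer more rigid. If $M^2$ is a complete non-flat surface with non-negative Gaussian curvature, then the slices are the only complete, and the only entire, maximal surfaces of the Lorentzian product $M^2\times\R_1$. Thus exactly one passes through each point. Related theorems are known, often under bounds on the height or on the hyperbolic angle, in locally symmetric spacetimes \cite{Ni}, products \cite{LS}, warped products \cite{ARR}, static spacetimes \cite{CPR} and spacetimes with a parallel null vector field \cite{PRR}. In all of them a symmetry of the ambient space is essential.

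Without symmetries even existence is a problem. The known theorems assume barriers \cite{Ge,B1}, a precompact domain of dependence \cite{B2}, asymptotic flatness together with control of the interior region \cite{B1,BCO}, or compact Cauchy hypersurfaces together with further hypotheses \cite{B3,GL}. In the spatially compact case Bartnik \cite{B3} conjectured that timelike geodesic completeness and the timelike convergence condition force a globally hyperbolic spacetime to be a product, and so to be foliated by maximal hypersurfaces. Proofs of this conjecture have recently been announced \cite{MO,MOT}. For non-compact Cauchy hypersurfaces there is no splitting, as the vacuum spacetimes of Christodoulou and Klainerman \cite{CK} show.

In this paper we prove that the maximal foliation survives. Our first main result is Theorem~\ref{foliation}, which concerns globally hyperbolic spacetimes with non-compact Cauchy hypersurfaces obeying the timelike convergence condition. If such a spacetime has no null line, then it is foliated by entire hypersurfaces of constant mean curvature, and these are maximal when the spacetime is timelike geodesically complete (Corollary~\ref{maxfol}). Here \textit{entire} means spacelike, achronal and closed as a subset, which is the natural substitute for being an entire graph. Nothing is assumed at infinity. In a null geodesically complete spacetime the absence of null lines follows from the generic condition of the singularity theorems. If null lines are present in such a spacetime, the foliation still exists, but some leaves may be totally geodesic null hypersurfaces.

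Our second main result is Theorem~\ref{CB}, which removes the product structure from the theorem of Albujer and Al\'\i as and keeps only the sign of the curvature. In a globally hyperbolic three-dimensional spacetime with non-negative curvature, that is, with non-negative energy density and pressures, two distinct complete achronal maximal surfaces are disjoint unless both are flat and totally geodesic. Since there is no angle function to work with, the proof studies the growth of the Lorentzian distance from one surface to the other on both sides of their intersection. In Theorem~\ref{unique} we combine the two results with an extension of the completeness theorem of Cheng and Yau, and obtain exactly one entire maximal surface through each point.

Example~\ref{wave} is a complete spacetime with non-negative curvature which has no entire maximal surface at all, so the hypothesis on null lines cannot be dropped. We should also point out what is not claimed. Our foliations have smooth leaves but are only shown to be continuous, the leaves are not asserted to be Cauchy hypersurfaces, and uniqueness is proved only in dimension three.

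\section{Preliminaries}

Throughout, $V^{n+1}$, $n\geq 2$, is a smooth, connected, globally hyperbolic spacetime with Levi-Civita connection $\nb$. We refer to \cite{HE} for causality theory. The Lorentzian distance $\tau(p,q)$ is finite and continuous. It is positive exactly when $p\ll q$, and it is then realized by a geodesic. A \textit{null line} is an inextendible achronal null geodesic. An \textit{entire} hypersurface is a smooth, connected, embedded spacelike hypersurface without boundary which is achronal and closed in $V$. In a product $M\times\R_1$ with $M$ complete these are the entire spacelike graphs.

The \textit{timelike convergence condition} means that $\Ric(X,X)\geq 0$ for timelike $X$. Following Andersson and Howard \cite{AH}, we say that $V$ has \textit{non-negative curvature} if
\[
\g{R(X,Y)Y}{X}\geq 0\quad\mbox{for all } X,Y,
\]
where $R(X,Y)=[\nb_X,\nb_Y]-\nb_{[X,Y]}$. This implies the timelike convergence condition. In dimension three it says that the Einstein tensor $G$ is positive semidefinite, and for $M^2\times\R_1$ it says that $K_M\geq 0$.

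Let $\Sigma$ be a spacelike hypersurface with future unit normal $N$. We put $AX=\nb_XN$ and $H=\tr A$. A normal variation $wN$ changes $H$ at the rate
\begin{equation}\label{variation}
\Delta w-(\|A\|^2+\Ric(N,N))w.
\end{equation}
If $n=2$ and $\Sigma$ is maximal, we denote its principal curvatures by $\pm\lambda$, $\lambda\geq 0$. The Gauss equation then reads
\begin{equation}\label{gauss}
K=G(N,N)+\lambda^2 .
\end{equation}

We call a smooth function $F$ \textit{eikonal} if $T=\nb F$ is a future unit timelike field. Its Hessian $S$ lives on $T^\perp$, and along the geodesics tangent to $-T$ it satisfies
\begin{equation}\label{riccati}
S'=S^2+R(\cdot,T)T.
\end{equation}
For the restriction of $F$ to $\Sigma$, put $W=-\g{T}{N}=\sqrt{1+|\nabla F|^2}$. The Gauss formula gives
\begin{equation}\label{hess}
\nabla^2F(X,X)=S(X^\perp,X^\perp)-W\g{AX}{X},\qquad |X^\perp|^2=|X|^2+dF(X)^2,
\end{equation}
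where $X^\perp$ is the projection of $X\in T\Sigma$ to $T^\perp$.

If $x\ll q$, moving $q$ slightly towards $x$ along a maximizing geodesic produces an eikonal function which supports $\tau(\cdot,q)$ from below at $x$. By \eqref{riccati}, and up to an arbitrarily small error, it satisfies at $x$
\begin{equation}\label{comparison}
\tr S\geq-\frac{n}{\tau(x,q)},\qquad\mbox{respectively}\qquad S\geq-\frac{1}{\tau(x,q)},
\end{equation}
under the timelike convergence condition, respectively under non-negative curvature. Together with \eqref{hess}, the first inequality and its time dual give Hawking's bounds:
\begin{equation}\label{hawking}
\begin{array}{ll}
H(x)\geq -n/\tau(x,q) & \mbox{at a positive interior maximum $x$ of } \tau(\cdot,q)|_\Sigma,\\
H(x)\leq n/\tau(q,x) & \mbox{at a positive interior maximum $x$ of } \tau(q,\cdot)|_\Sigma.
\end{array}
\end{equation}

Finally, $\tau$ is locally semiconvex where it is positive \cite{Mc}. A semiconvex function $\phi$ is twice differentiable almost everywhere. A continuous lower bound which holds almost everywhere for $\Delta\phi$, or for $\mathrm{div}(\nabla\phi/\sqrt{1+|\nabla\phi|^2})$, also holds in the sense of distributions, as one sees by mollifying and using Fatou's lemma.

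\section{A foliation theorem for spatially open spacetimes}

Define the future and past lifetimes of $p\in V$ by
\[
\tau^+(p)=\sup_q\tau(p,q),\qquad \tau^-(p)=\sup_q\tau(q,p).
\]
They take values in $(0,\infty]$, and they are infinite if $V$ is timelike geodesically complete.

\begin{theorem}\label{foliation}
Let $V^{n+1}$ be a globally hyperbolic spacetime with non-compact Cauchy hypersurfaces which obeys the timelike convergence condition. Assume that $V$ either contains no null line or is null geodesically complete. Then $V$ has a continuous foliation by smooth, closed, achronal hypersurfaces, each of which is either spacelike with constant mean curvature, or null and totally geodesic. If the leaf through $p$ is spacelike, its mean curvature satisfies
\begin{equation}\label{Hbound}
-\frac{n}{\tau^+(p)}\leq H\leq\frac{n}{\tau^-(p)}.
\end{equation}
\end{theorem}

The null leaves are ruled by null lines. This leads to the following consequence.

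\begin{corollary}\label{maxfol}
Let $V^{n+1}$ be a globally hyperbolic spacetime with non-compact Cauchy hypersurfaces which obeys the timelike convergence condition and contains no null line. Then $V$ is foliated by entire hypersurfaces of constant mean curvature. If $V$ is timelike geodesically complete, all of them are maximal. If none of them is maximal, then either every timelike geodesic is past incomplete or every timelike geodesic is future incomplete.
\end{corollary}

By \cite{BS} we may write $V=\R\times\mathcal{C}$, where the slices $\{t\}\times\mathcal{C}$ are spacelike Cauchy hypersurfaces orthogonal to the future timelike field $\partial_t$. The tilt of a spacelike hypersurface is $\nu=-\g{N}{\partial_t/|\partial_t|}$. We shall use two estimates of Bartnik. They apply to spacelike hypersurfaces $\Sigma$ in a fixed compact set, whose mean curvature is the restriction of an ambient function with a fixed $C^1$ bound.
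\begin{enumerate}
\item[(B1)] If $\Sigma$ is compact and $\partial\Sigma$ is a fixed smooth submanifold of $\{t=0\}$, then $\nu$ is uniformly bounded \cite[Theorem 3.1]{B1}.
\item[(B2)] Let $\vartheta$ be a fixed smooth function with timelike gradient. If $\Sigma\cap\{\vartheta\geq 0\}$ is compact and misses $\partial\Sigma$, then $\nu$ is uniformly bounded on $\{\vartheta\geq\delta\}$ for each $\delta>0$ \cite[Theorem 3.1]{B2}.
\end{enumerate}
Once $\nu$ is bounded the mean curvature equation is uniformly elliptic, and the higher estimates are standard. The next lemma is also due to Bartnik \cite{B2}; we recall how it follows from (B2).

\begin{lemma}\label{regularity}
Let $\Sigma_k$ be spacelike graphs over an open subset of $\mathcal{C}$, with uniformly bounded constant mean curvatures, which converge uniformly to an achronal graph $\Sigma$. If $p\in\Sigma$ is not an interior point of a null geodesic segment contained in $\Sigma$, then near $p$ the limit is smooth and spacelike and the convergence is smooth.
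\end{lemma}

\begin{proof}
An achronal set contains no broken null geodesic. Reversing time if necessary, we may thus assume that no future null segment from $p$ lies in $\Sigma$. We use the causal relation and the distance of a small convex neighbourhood of $p$. A causal segment joining two points of $\Sigma$ lies in $\Sigma$, because $\Sigma$ is an achronal graph. Hence $J^+(p)\cap\Sigma=\{p\}$. Fix a small closed coordinate ball $B$ about $p$. If $q\ll p$ is close to $p$, then $J^+(q)\cap\partial B$ misses $\Sigma$, and so misses $\Sigma_k$ for large $k$. Now apply (B2) in $B$ to $\vartheta=\tau(q,\cdot)-\tau(q,p)/2$.
\end{proof}

The idea of the proof of Theorem~\ref{foliation} is to keep a distant boundary fixed and to vary the mean curvature. Artificial barriers make this Dirichlet problem solvable, and their sign is such that \eqref{hawking} still controls the solutions.

\begin{proof}[Proof of Theorem~\ref{foliation}]
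\textit{Step 1: a family of Dirichlet problems.} Take an exhaustion of $V$ by compact sets $K_k\subset\mathrm{int}\,K_{k+1}$, and fix $k$. Choose $b>0$ and a smooth compact connected domain $D\subset\mathcal{C}$ such that
\[
K_k\subset(-b,b)\times\mathrm{int}\,D,\qquad J^\pm(K_k)\cap\{t=0\}\subset\{0\}\times\mathrm{int}\,D .
\]
Call a smooth function $\mathcal{H}$ on $[-b-1,b+1]\times D$ admissible if $d\mathcal{H}\geq 0$ on future causal vectors, $\mathcal{H}$ is larger than the mean curvature of the slice on the top face, and $\mathcal{H}$ is smaller than it on the bottom face. The admissible functions form a convex set. Consider the spacelike graphs of functions $u:D\to(-b-1,b+1)$ with
\[
H=\mathcal{H},\qquad u|_{\partial D}=0 .
\]
As $\mathcal{H}$ runs through a segment of admissible functions, these solutions form a compact set. Indeed, (B1) gives estimates for all derivatives, and by the maximum principle a limit cannot touch the top or bottom face. By \eqref{variation} the linearized operator is
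\[
\mathcal{L}=\Delta-(\|A\|^2+\Ric(N,N)+d\mathcal{H}(N)).
\]
It is invertible under Dirichlet conditions, since the term in brackets is non-negative and $\partial D\neq\emptyset$. So every solution can be continued smoothly along any such segment. To start, let $H_0(x)$ be the mean curvature of $\{t=0\}$. Then $\mathcal{H}=H_0(x)+Ct$ is admissible for large $C$ and has the solution $u=0$.

Choose a smooth non-decreasing function $\varphi$, vanishing on $[-b,b]$, such that $h+\varphi(t)$ is admissible for all $h\in[-k,k]$. We obtain a smooth family of solutions $u_{k,h}$ of
\[
H=h+\varphi(t),\qquad -k\leq h\leq k.
\]
Its normal speed satisfies $\mathcal{L}w=1$ and $w|_{\partial D}=0$. Hence $w<0$, and $u_{k,h}$ is strictly decreasing in $h$, in the interior of $D$. Extend $u_{k,h}$ by zero to $\mathcal{C}$ and let $\Sigma_{k,h}$ be its graph. It is achronal, because $t-u_{k,h}$ increases along future timelike curves. Inside $K_k$ it is smooth and has constant mean curvature $h$.

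\textit{Step 2: the bound on $h$.} We claim that, for $q\in K_k$ and $p\in V$,
\begin{equation}\label{key}
\begin{array}{ll}
h\leq n/\tau(q,p) & \mbox{if $q\ll p$ and $p$ lies on or below } \Sigma_{k,h},\\
h\geq -n/\tau(p,q) & \mbox{if $p\ll q$ and $p$ lies on or above } \Sigma_{k,h}.
\end{array}
\end{equation}
In the first case $\tau(q,\cdot)$ vanishes on the part of $\Sigma_{k,h}$ over $\mathcal{C}\setminus\mathrm{int}\,D$. It therefore attains a maximum on $\Sigma_{k,h}$, not smaller than $\tau(q,p)$, at a point $x$ over $\mathrm{int}\,D$. There $t(x)>t(q)>-b$, so $\varphi\geq 0$, and \eqref{hawking} gives $h\leq H(x)\leq n/\tau(q,p)$. The second case is dual.

In particular, any given $p$ lies above $\Sigma_{k,k}$ and below $\Sigma_{k,-k}$ for large $k$. Hence it lies on some $\Sigma_{k,h}$.

\textit{Step 3: passage to the limit.} Fix a probability measure $\mathfrak{m}$ on $V$ with smooth positive density, and reparametrize the $k$-th family by $a=\mathfrak{m}\{t<u_{k,h}\}$. By Step 2 the range of $a$ exhausts $(0,1)$ as $k\to\infty$. We write $u_k^a$ and $h_k(a)$; the first is non-decreasing and the second decreasing in $a$.

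Spacelike graphs are uniformly Lipschitz in compact subsets of $V$. So the functions $\arctan u_k^a$ are locally equicontinuous. After passing to a subsequence, for every rational $a$ the $u_k^a$ converge locally uniformly to a continuous function $u^a:\mathcal{C}\to[-\infty,\infty]$, with $\mathfrak{m}\{t<u^a\}=a$. Now let $a_k\to a\in(0,1)$ be arbitrary. Every subsequential limit of $u_k^{a_k}$ lies between $u^{a'}$ and $u^{a''}$ for all rationals $a'<a<a''$. The region between two such limits is thus open and $\mathfrak{m}$-null, hence empty. So $u_k^{a_k}$ converges to a function $u^a$ which depends only on $a$. By Helly's theorem we may also assume that $h_k(a)\to h(a)\in[-\infty,\infty]$ for every $a$.

Let $\Sigma^a$ be the graph of $u^a$ over the open set where it is finite. This is a closed, achronal, possibly disconnected Lipschitz hypersurface. By \eqref{key}, the number $h(a)$ satisfies \eqref{Hbound} at every $p\in\Sigma^a$, and in particular it is finite. The sets $\Sigma^a$ cover $V$. Indeed, for large $k$ a given $p$ lies on the graph of some $u_k^{a_k}$, and
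\[
0<\mathfrak{m}(I^-(p))\leq a_k\leq 1-\mathfrak{m}(I^+(p))<1 .
\]

\textit{Step 4: regularity.} Call $p\in\Sigma^a$ regular if $\Sigma^a$ is smooth and spacelike near $p$, with $H=h(a)$. By Lemma~\ref{regularity}, a point which is not regular is interior to a null segment in $\Sigma^a$. No point of such a segment is regular. Since $\Sigma^a$ is closed and achronal, the segment therefore extends to a null line $\eta\subset\Sigma^a$. If $V$ has no null line, every point is regular.

Otherwise $V$ is null geodesically complete, and $\Ric\geq 0$ on null vectors by continuity. Galloway's null splitting theorem \cite[Section 4]{Ga} then says that the components of $\partial I^+(\eta)$ and $\partial I^-(\eta)$ containing $\eta$ coincide, and form a smooth, closed, totally geodesic null hypersurface $\mathcal{N}_\eta$. Since $I^+(\eta)$ lies above $\Sigma^a$ and $I^-(\eta)$ lies below it, $\mathcal{N}_\eta$ is contained in $\Sigma^a$, and is thus one of its components. So each component of $\Sigma^a$ is of one of the two types in the statement.

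\textit{Step 5: the components form a foliation.} Suppose that a component of $\Sigma^a$ meets a component of $\Sigma^{a'}$, with $a<a'$. As $u^a\leq u^{a'}$, they are tangent there and have the same causal type. If they are spacelike, the lower one has mean curvature $h(a)\geq h(a')$, and they coincide by the strong maximum principle. If they are null, they share the generator $\eta$ through a common point, and both equal $\mathcal{N}_\eta$. Hence the components form a partition of $V$.

Near a point $(t_0,x_0)$, the components through $(t,x_0)$, for $t$ close to $t_0$, are graphs of functions $u_t$ over a fixed neighbourhood of $x_0$. These graphs are uniformly Lipschitz, strictly ordered, and leave no gaps. So $(t,x)\mapsto(u_t(x),x)$ is a continuous foliation chart.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{maxfol}]
Only the last assertion remains. The mean curvature of the leaves is a locally bounded function on $V$ by \eqref{Hbound}, and so it is continuous by Lemma~\ref{regularity}. If it never vanishes it has a fixed sign. Then \eqref{Hbound} shows that $\tau^-$ is finite everywhere or that $\tau^+$ is finite everywhere.
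\end{proof}

\begin{remark}
Null completeness is used only through Galloway's theorem. The preprint \cite[Theorem 5.1]{MOT} obtains the same conclusion from timelike completeness. Granting that result, every timelike geodesically complete, globally hyperbolic spacetime with non-compact Cauchy hypersurfaces which obeys the timelike convergence condition is foliated by maximal and totally geodesic null hypersurfaces. Apart from compactness, these are exactly the hypotheses of Bartnik's conjecture.
\end{remark}

\section{A Calabi-Bernstein theorem for maximal surfaces}

We now turn to uniqueness. Completeness of a surface refers to the induced Riemannian metric, and surfaces are connected and embedded.

\begin{theorem}\label{CB}
Let $V^3$ be a globally hyperbolic spacetime with non-negative curvature, and let $\Sigma$ and $\Sigma'$ be complete achronal maximal surfaces in $V$ with a common point. Then either $\Sigma=\Sigma'$, or both surfaces are flat and totally geodesic.
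\end{theorem}

No completeness of $V$ is required. The spacelike planes of $\R^3_1$ show that the second alternative occurs. The non-trivial complete maximal graphs in $\mathbb{H}^2\times\R_1$ of \cite{AA} show that the curvature hypothesis cannot be omitted.

By \eqref{gauss} we have $K\geq\lambda^2$, so a flat maximal surface is totally geodesic. For the rest of this section we assume that $\Sigma\neq\Sigma'$ and that $\Sigma$ is not flat, and we look for a contradiction. Primes refer to $\Sigma'$. We write $d$ for the distance of $\Sigma$, $B_r$ for the open ball about a fixed point $o\in\Sigma$, and $|\cdot|$ for area. By the Cohn-Vossen inequality, $\lambda$ and $\lambda'$ are square integrable. Since $|B_r|\leq\pi r^2$, it follows that
\begin{equation}\label{small}
\int_{B_r}\lambda=o(r)\quad(r\to\infty),\qquad |\{\lambda'>\kappa\}|=o(\kappa^{-2})\quad(\kappa\to0).
\end{equation}

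Define $f^\pm:\Sigma\to[0,\infty]$ by
\[
f^+(x)=\sup_{x'\in\Sigma'}\tau(x,x'),\qquad f^-(x)=\sup_{x'\in\Sigma'}\tau(x',x).
\]
The sets $\Omega^\pm=\{f^\pm>0\}$ are open, and they are disjoint because $\Sigma'$ is achronal. Both are non-empty. Otherwise, by the strong maximum principle, the two surfaces would coincide near each common point, and following geodesics in the two complete surfaces we would get $\Sigma=\Sigma'$. We write $f,\Omega$ for either pair $f^\pm,\Omega^\pm$. By time duality it is enough to give the proofs for $f^+$.

The plan is the following. Where $f$ grows at most linearly it is asymptotically subharmonic. Since $\Sigma$ has an angle deficit at infinity, the argument of Carleman and Ahlfors then makes $f^+f^-$ grow faster than $r^2$. On the other hand, where $f$ is much larger than $r$, the set $\Omega$ leaves room for at most half of the surface, and this cannot happen for both signs.

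We begin with two lemmas on the distance functions.

\begin{lemma}\label{point}
Let $q\in V$ and $\phi=\tau(\cdot,q)|_\Sigma$. On $\{\phi>0\}$, in the sense of distributions,
\[
\Delta\phi^2\geq-4,\qquad \mathrm{div}\frac{\nabla\phi}{\sqrt{1+|\nabla\phi|^2}}\geq-\lambda-\frac{2}{\phi}.
\]
\end{lemma}

\begin{proof}
At a point of twice differentiability take an orthonormal basis with $\nabla\phi$ a multiple of $e_1$. By \eqref{hess} and \eqref{comparison},
\[
\phi_{11}\geq-\frac{W^2}{\phi}-WA_{11},\qquad \phi_{22}\geq-\frac1\phi-WA_{22},\qquad W=\sqrt{1+|\nabla\phi|^2}.
\]
Now $A_{11}=-A_{22}\in[-\lambda,\lambda]$, and the divergence in the statement equals $(W^{-2}\phi_{11}+\phi_{22})/W$. Both inequalities follow.
\end{proof}

The supremum defining $f$ need not be attained, so we penalize it. Let $\varrho=\sqrt{1+d'(o',\cdot)^2}$ for some $o'\in\Sigma'$. Off the cut locus of $o'$ we have $|\nabla\varrho|\leq1$ and $\nabla^2\varrho\leq1$. Put
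\[
f_\eps(x)=\sup_{x'\in\Sigma'}\big(\tau(x,x')-\eps\varrho(x')\big)^+ .
\]
Then $f_\eps$ increases to $f$ as $\eps\to0$. On a set where $f\leq M$, only the compact set $\{\varrho\leq M/\eps\}$ matters. So $f_\eps$ is continuous on such a set, and semiconvex near the interior points where it is positive.

\begin{lemma}\label{surface}
Suppose that $f\leq M$ on an open set $E\subset\Sigma$, and let $0<\eps\leq\min\{1/2,1/(4M)\}$. Then, almost everywhere on $E\cap\{f_\eps>0\}$,
\begin{equation}\label{rough}
\Delta f_\eps\geq-\frac{2}{f_\eps}|\nabla f_\eps|^2-4\eps .
\end{equation}
Moreover, for each $\kappa\geq3\eps$, the inequality
\begin{equation}\label{fine}
\Delta f_\eps\geq-\kappa|\nabla f_\eps|^2-4\eps
\end{equation}
holds on $E\cap\{f_\eps>0\}$ outside a set of area at most $4|\{\lambda'>\kappa/3\}|$.
\end{lemma}

\begin{proof}
Off the cut locus of $o'$, let $T$ be the future unit timelike field along $\Sigma'$ with tangential part $-\eps\nabla\varrho$. Let $\Pi(x')$ be the point, if any, where the geodesic $\exp_{x'}(-sT)$, $s>0$, meets $\Sigma$. By achronality and transversality, $\Pi$ is a smooth map on an open subset of $\Sigma'$. By Sard's theorem we need only consider regular values $x$ of $\Pi$ at which $f_\eps$ is positive and twice differentiable.

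Let $x'$ realize $f_\eps(x)$ and put $\tau=\tau(x,x')$, so that $\max\{\eps,f_\eps(x)\}<\tau\leq M$. At $x'$ the function $\varrho$ has a smooth lower support. Hence $x'$ is not in the cut locus \cite[Proposition 2.5]{CMS}. By the first variation formula, a maximizing geodesic from $x$ to $x'$ arrives with velocity $T$, and so $\Pi(x')=x$. By the second variation formula, the map $(y',s)\mapsto\exp_{y'}(-sT)$ is regular at $(x',s)$ for $0\leq s<\tau$. It is also regular for $s=\tau$, by the choice of $x$. Thus $F=s-\eps\varrho(y')$ is an eikonal function near this geodesic, and it supports $f_\eps$ from below at $x$.

Let $S_0$ be the Hessian of $F$ at $x'$. There $1\leq W'^2\leq1+\eps^2$, and \eqref{hess} on $\Sigma'$ gives
\begin{equation}\label{S0}
S_0(X^\perp,X^\perp)\geq W'\g{A'X}{X}-\eps|X|^2 .
\end{equation}
The solution of \eqref{riccati} exists on $[0,\tau]$, so $S_0\leq1/\tau$. Taking a principal direction in \eqref{S0} we find $W'\lambda'-\eps\leq 5/(4\tau)$. Since $\eps\leq1/(4\tau)$,
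\[
k:=W'\lambda'(x')+\eps\leq 2/\tau .
\]
From \eqref{S0} and $\tr A'=0$ we also get $S_0\geq-k$ and $\tr S_0\geq-k\eps^2-2\eps\geq-4\eps$. By \eqref{riccati} and the curvature hypothesis $S$ is non-decreasing along the geodesic, so these two bounds hold all the way to $x$. Taking the trace of \eqref{hess} on the maximal surface $\Sigma$, we obtain at $x$
\[
\Delta f_\eps\geq\Delta F=\tr S+|\nabla F|^2S(e,e)\geq-4\eps-k|\nabla f_\eps|^2,
\]
for a suitable unit vector $e\in T^\perp$. This proves \eqref{rough}. It also proves \eqref{fine}, unless $\lambda'(x')>\kappa/3$. The Jacobian of $\Pi$ at $x'$ is
\[
\frac{W'}{W}\exp\Big(-\int_0^\tau\tr S\Big)\leq W'e^{4\eps M}\leq4,
\]
and the area formula bounds the exceptional set.
\end{proof}

By \eqref{rough} we have
\begin{equation}\label{cube}
\Delta f_\eps^3\geq-12\eps M^2\quad\mbox{on } E\cap\{f_\eps>0\}.
\end{equation}
It follows that \textit{no component $O$ of $\Omega^\pm$ is relatively compact}. Indeed, $\overline O\neq\Sigma$, so if $\overline O$ were compact there would be a smooth function on $\Sigma$ with Laplacian at least $1$ on $\overline O$. Lemma~\ref{point} and the maximum principle would bound $\tau(\cdot,q)$ on $O$, uniformly in $q\in\Sigma'$. Then \eqref{cube} would give $f_\eps^3\leq C\eps$ on $O$, and so $f=0$ there.

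In particular $\Sigma$ is not compact. Being complete and non-flat with $K\geq0$, it is a plane. We shall use two standard consequences of Toponogov's theorem (see \cite{Pe}). There is $c_0\in(0,1)$ such that, for all large $\rho$,
\begin{equation}\label{spheres}
\partial B_\rho \mbox{ is a Jordan curve with interior } B_\rho,\qquad \mathrm{diam}\,\partial B_\rho\leq(2-c_0)\rho .
\end{equation}
The first holds because $d(o,\cdot)$ has no critical points outside a compact set. If the second failed, $\Sigma$ would contain a line and would be flat.

Call a minimizing geodesic from $a$ to $b$ an \textit{$r$-chord} if $d(a,b)\leq d(o,a)+d(o,b)-4r$. An $r$-chord does not meet $B_{2r}$. The next lemma describes the case where $f$ is large.

\begin{lemma}\label{polygon}
Fix $\Lambda\geq3$, let $r$ be sufficiently large, and put $B=B_{\Lambda r}$. Let $P$ be a component of $\Omega\cap B$ containing a point $x_0\in B_r$ with $f(x_0)>60\Lambda^2r$. Let $D\subset B\setminus P$ be a connected set which meets $B_r$. Then every closed polygon in $B$ whose vertices lie in $D$ and whose sides are $r$-chords has winding number zero about $o$.
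\end{lemma}

\begin{proof}
Put $t=20\Lambda^2r$, and choose $q\in\Sigma'$ so that $\phi=\tau(\cdot,q)$ satisfies $\phi(x_0)>3t$. Let
\[
\chi=\min\{1,(\phi/t-1)^+\}\ \mbox{ on } P,\qquad \chi=0\ \mbox{ on } B\setminus P .
\]
Since $\phi=0$ on $\partial P\cap B$, the function $\chi$ is locally Lipschitz on $B$ and vanishes near $D$.

The component $Q$ of $\{\phi>2t\}\cap B_{2r}$ containing $x_0$ reaches $\partial B_{2r}$. To see this, take $y$ with $d(o,y)=3r$. On $B_{2r}$ the function $\xi=125r^3/d(y,\cdot)$ satisfies $\Delta\xi\geq1$ and $0<\xi\leq125r^2$. By Lemma~\ref{point}, $\phi^2+4\xi$ is subharmonic on $Q$. If $\overline Q\subset B_{2r}$, this would give $9t^2\leq4t^2+500r^2$, which is false.

Suppose that some polygon as in the statement winds about $o$, and hence about $x_0$. Join its vertices to one point of $D$ by paths in $B\setminus\mathrm{supp}\,\chi$. This writes the polygon as a sum of loops, each made of a single $r$-chord and a path missing $\mathrm{supp}\,\chi$. One of these loops, suitably oriented, has positive winding number about $x_0$. Let $c$ be its chord, running from $a$ to $b$, and let $U$ be the set of points about which its winding number is positive. Then $\overline U\subset B$ by \eqref{spheres}, and $Q\subset U$. On $\mathrm{supp}\,\chi$ the characteristic function of $U$ jumps only along a part $c_U$ of $c$, and there $U$ lies on the left.

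We integrate the second inequality of Lemma~\ref{point} against $\chi$ over $U$. As $p^2/\sqrt{1+p^2}\geq p-1$, the result is
\begin{equation}\label{flux}
\int_U|\nabla\chi|\leq\int_{c_U}\chi\,ds+\int_B\lambda+\frac{3|B|}{t}.
\end{equation}
Next consider the $1$-Lipschitz function
\[
\psi=\min\{d(a,\cdot),\ d(a,B_{2r})+d(\cdot,B_{2r})\}.
\]
It is constant on $B_{2r}$. Since $c$ is an $r$-chord, $\psi$ is the arclength along $c$. By Stokes' theorem,
\[
\int_{c_U}\chi\,ds=\int_Ud\chi\wedge d\psi\leq\int_{U\setminus B_{2r}}|\nabla\chi| .
\]
Combining this with \eqref{flux} and \eqref{small}, we get
\begin{equation}\label{upper}
\int_{U\cap B_{2r}}|\nabla\chi|\leq o(r)+\frac{3\pi}{20}\,r .
\end{equation}

On the other hand, $\chi1_U$ is Lipschitz on $B_{2r}$. It equals $1$ on $Q$ and $0$ on $D$. Both sets meet each of the Jordan curves $\partial B_\rho$, $r<\rho<2r$. So every level set of $\chi1_U$ with value in $(0,1)$ meets all these curves, and has length at least $r$. By the coarea formula the left side of \eqref{upper} is at least $r$, a contradiction for large $r$.
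\end{proof}

\begin{lemma}\label{notboth}
There is a constant $L$ such that $\min\{\sup_{B_r}f^+,\sup_{B_r}f^-\}\leq Lr$ for all large $r$.
\end{lemma}

\begin{proof}
Put $\rho=4r/c_0$, $\Gamma=\partial B_\rho$, $B=B_{3\rho}$ and $L=60(12/c_0)^2$. By \eqref{spheres}, every minimizing geodesic between points of $\Gamma$ is an $r$-chord in $B$. Suppose that $f^\pm(x^\pm)>Lr$ at points $x^\pm\in B_r$, and let $P^\pm$ be the component of $\Omega^\pm\cap B$ containing $x^\pm$. Both reach $\partial B$.

Let $D^+$ be the component of $B\setminus P^+$ which contains $P^-$, and let $D^-$ be the closure of $B\setminus D^+$ in $B$. The set $D^-$ is connected too, because $B$ and $P^+$ are. The sets $D^\pm$ are closed in $B$, they cover $B$, and $P^\mp\subset D^\pm\subset B\setminus P^\pm$. Both meet $\Gamma$, so there is a point $a\in\Gamma\cap D^+\cap D^-$.

For some $b\in\Gamma$ there are two minimizing geodesics from $a$ to $b$ which together wind about $o$. Otherwise the angle swept about $o$ by a minimizing geodesic from $a$ to $b$ would depend only on $b$. It would then define a continuous branch of the argument on $\Gamma$, which is impossible. Now $b$ lies in $D^+$ or in $D^-$, and in either case the bigon contradicts Lemma~\ref{polygon}.
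\end{proof}

To treat the case where $f$ is not large we use conformal coordinates. By Huber's theorems \cite{Hu1,Hu2}, $\Sigma$ is isometric to $(\mathbb{C},e^{2v}|dz|^2)$, with $o=0$ and
\begin{equation}\label{normal}
v(z)=v(0)-\int\log|1-z/w|\,d\mu(w),\qquad d\mu=\frac{K\,dA}{2\pi}.
\end{equation}
The total mass of $\mu$ is $1-\beta$, where $0\leq\beta<1$. We write $\D_s=\{|z|<s\}$ and $M^\pm(s)=\sup_{\D_s}f^\pm$.

Let $\hat\Omega\supset\Omega$ be the union of all closed Euclidean discs whose boundary circles lie in $\Omega$. The sets $\hat\Omega^\pm$ are open. They are disjoint, because no component of $\Omega^\pm$ is bounded. If $\zeta\notin\hat\Omega$, then $f$ vanishes somewhere on every circle centred at $\zeta$. Suppose also that $f\leq M$ on the disc of centre $\zeta$ and radius $\rho$. Then \eqref{cube} and the Beurling projection theorem \cite{GM} give, on letting $\eps\to0$,
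\begin{equation}\label{beurling}
f(z)^3\leq\frac4\pi M^3\Big(\frac{|z-\zeta|}{\rho}\Big)^{1/2}\quad\mbox{for } |z-\zeta|<\rho .
\end{equation}

Define the length scale $\ell(s)$ by $\log\ell(s)=v(0)+\log s-\int\log^+(s/|w|)\,d\mu(w)$. Its logarithmic derivative $s\ell'/\ell=1-\mu(\D_s)$ decreases to $\beta$. So, for $\Lambda\geq 1$,
\begin{equation}\label{ell}
\ell(\Lambda s)\leq\Lambda\ell(s),\qquad \lim_{s\to\infty}\ell(\Lambda s)/\ell(s)=\Lambda^\beta .
\end{equation}
If we divide lengths by $\ell(s)$ and the coordinate by $s$, the metric becomes $e^{2v_s}|dz|^2$, where
\[
v_s(z)=-\int\log\frac{|z-w|}{\max\{1,|w|\}}\,d\mu_s(w)\geq-\log(1+|z|)
\]
and $\mu_s$ is the image of $\mu$ under $w\mapsto w/s$.

\begin{lemma}\label{cone}
We have $\beta>0$. As $s\to\infty$, the distance of $e^{2v_s}|dz|^2$ converges locally uniformly to the distance of the cone $|z|^{2\beta-2}|dz|^2$.
\end{lemma}

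\begin{proof}
Suppose that $\beta=0$. Split $\mu$ into a compactly supported part of mass $6/7$ and a remainder $\tilde\mu$. By \eqref{normal} and Jensen's inequality,
\[
e^{v(z)}\leq C|z|^{-6/7}\int|1-z/w|^{-1/7}\,d\tilde\mu(w)\quad\mbox{for large } |z| .
\]
So a radial segment from radius $s/2$ to radius $s$ has length at most $Cs^{1/7}$, and $\D_s\subset B_{Cs^{1/7}}$. But \eqref{beurling}, with fixed points $z\in\Omega^\pm$ and $\zeta\in\Omega^\mp$, gives $M^\pm(s)\geq cs^{1/6}$. This contradicts Lemma~\ref{notboth}.

The measures $\mu_s$ concentrate at $0$. So for each $\delta>0$ we have $v_s\geq(\beta-1)\log(|z|+\delta)-o(1)$ locally uniformly, which gives the lower bound for the distances. Also $v_s\to(\beta-1)\log|z|$ in $L^1$ on every segment. Take $p>1$ with $p(1-\beta)<1$. Jensen's inequality bounds $\int e^{pv_s}|dz|$ uniformly over the segments in a compact set. Hence the lengths of segments converge and the distances are equicontinuous, which gives the upper bound.
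\end{proof}

Put $m^\pm(s)=M^\pm(s)/\ell(s)$. Given $\Lambda>8$ and $z\in\Omega\cap\D_s$, let $D_z$ be the component of $\hat\Omega\cap\D_{\Lambda s}$ containing $z$. Let $\theta_z(t)$ be the angular measure of $D_z$ on the circle of radius $t$.

\begin{lemma}\label{carleman}
There is an absolute constant $C$ with the following property. Fix $\Lambda>8$ and $L>0$. If $s$ is sufficiently large and $m(\Lambda s)\leq L$, then
\[
f(z)\leq M(\Lambda s)\Big(C\exp\Big(-\pi\int_{2s}^{\Lambda s/4}\frac{dt}{t\,\theta_z(t)}\Big)+\Lambda^{-2}\Big)\quad\mbox{for } z\in\Omega\cap\D_s .
\]
\end{lemma}

\begin{proof}
Put $\sigma=\Lambda s/2$, $\delta=\Lambda^{-2}$ and $M=M(2\sigma)\leq2L\ell(\sigma)$. Let $\omega$ be the harmonic measure of $\partial\D_\sigma$ in $\hat\Omega\cap\D_\sigma$. Large circles about $0$ meet both $\Omega^+$ and $\Omega^-$, so none of them lies in $\hat\Omega$. The Carleman-Tsuji inequality \cite[Theorem III.67]{Ts} then says that $\omega(z)$ is at most the exponential term above. It remains to prove that $f\leq M(\omega+\delta)$ on $\Omega\cap\D_\sigma$. We use the contact set argument of Alexandrov, Bakelman and Pucci.

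Rescale the coordinate so that $\sigma=1$, and write $D$ and $\Delta_0$ for Euclidean derivatives. If the inequality fails, then for all small $\eps$ the function $h=f_\eps/M$ exceeds $\omega+\delta$ somewhere. Consider the compact set $Z=\{|z|\leq1,\ h\geq\delta/2\}$. By \eqref{beurling}, its Euclidean distance to the complement of $\hat\Omega$ is bounded below in terms of $\delta$. Interior estimates, and reflection in the unit circle, then bound $|D\omega|$ on $Z$ in terms of $\delta$.

Let $\Phi=h-\omega+\delta|z|^2/8$. For every vector $p$ with $|p|\leq\delta/8$, the function $\Phi+p\cdot z$ exceeds $7\delta/8$ somewhere in $Z$ and is at most $3\delta/4$ on $\partial Z$. So its maximum on $Z$ is attained in the interior. Let $\Gamma$ be the set of all these maximum points. Almost everywhere on $\Gamma$,
\begin{equation}\label{contact}
|Dh|\leq C_1,\qquad D^2\Phi\leq0,\qquad \Delta_0h\leq-\delta/2,
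\end{equation}
where $C_1$ depends only on $\delta$.

Take $\eps$ so small, for the given $s$, that the term $4\eps$ in Lemma~\ref{surface} contributes at most $\delta/4$ to $\Delta_0h$. Then \eqref{rough} gives $\Delta_0h\geq-4C_1^2/\delta-\delta/4$ almost everywhere on $\Gamma$. So $|D^2\Phi|$ is bounded there in terms of $\delta$. Since $\Phi$ is semiconvex,
\[
\pi(\delta/8)^2\leq\int_\Gamma|\det D^2\Phi| .
\]
Hence the Euclidean measure of $\Gamma$ is bounded below in terms of $\delta$. As $v_\sigma\geq-\log2$ on the unit disc, the area of $\Gamma$ in $\Sigma$ is at least $c(\delta)\ell(\sigma)^2$.

Now put $\kappa=\delta/(16C_1^2L\ell(\sigma))$ and require $\eps\leq\kappa/3$. At a point of $\Gamma$, inequality \eqref{fine} would give $\Delta_0h\geq-\kappa MC_1^2-\delta/4\geq-3\delta/8$, against \eqref{contact}. So \eqref{fine} fails almost everywhere on $\Gamma$. By Lemma~\ref{surface} and \eqref{small}, and because $\ell(\sigma)\to\infty$, the area of $\Gamma$ is $o(\ell(\sigma)^2)$. This is a contradiction for large $s$.
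\end{proof}

\begin{lemma}\label{half}
Let $\gamma=(1+\beta)/2$. There is $C_2\geq2$, depending only on $\beta$, such that for each $\Lambda>4C_2$ there is $L$ with the following property. If $s$ is sufficiently large and $m^\pm(s)\geq L$, then $\theta_z(t)\leq\pi/\gamma$ for all $z\in\Omega^\mp\cap\D_s$ and $C_2s\leq t<\Lambda s$.
\end{lemma}

\begin{proof}
Put $r=2\ell(s)/\beta$. By Lemma~\ref{cone}, $\D_s\subset B_r$ and $\D_{\Lambda s}\subset B_{\Lambda r}$ for large $s$. Suppose that $\theta_z(t)>\pi+\delta$, where $\delta=\pi/\gamma-\pi$. Then $D_z\cap(-D_z)$ has angular measure greater than $2\delta$ on the circle of radius $t$. So $D_z$ contains four points $\pm z_1,\pm z_2$ of that circle which divide it into arcs of angle at most $\pi-\delta/2$.

In the limit cone these points are at distance $\rho=(t/s)^\beta/\beta$ from the vertex. Consecutive ones are joined by unique minimizing geodesics, of length at most $2\rho\sin(\pi\beta/2)$, and the resulting quadrilateral winds once about the vertex. Choose $C_2$ so that $2\rho(1-\sin(\pi\beta/2))>9/\beta$ for $t\geq C_2s$. The rescaled configurations of four points form a compact set. So Lemma~\ref{cone} shows that, for large $s$, minimizing geodesics of $\Sigma$ between consecutive points are $r$-chords in $B_{3\Lambda r}$, and form a polygon which winds once about $o$. If $L$ is large, this contradicts Lemma~\ref{polygon} with $3\Lambda$ in place of $\Lambda$ and $D=D_z$.
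\end{proof}

\begin{proof}[Proof of Theorem~\ref{CB}]
We claim that there are $\Lambda$ and $L_0$ such that, with $L_1=2\Lambda L_0$, the following hold for all large $s$.
\begin{enumerate}
\item[(a)] $\min\{m^+(s),m^-(s)\}<L_0$.
\item[(b)] If $m^+(\Lambda s)\leq L_1$ and $m^-(\Lambda s)\leq L_1$, then $m^+(\Lambda s)m^-(\Lambda s)\geq2m^+(s)m^-(s)$.
\item[(c)] If $m^\pm(s)\geq L_0$ and $m^\mp(\Lambda s)\leq L_1$, then $m^\mp(\Lambda s)\geq2m^\mp(s)$.
\end{enumerate}
For $z^\pm\in\Omega^\pm\cap\D_s$ we have $\theta_{z^+}+\theta_{z^-}\leq2\pi$, and so $\pi/\theta_{z^+}+\pi/\theta_{z^-}\geq2$. In the situation of (b), Lemma~\ref{carleman} and \eqref{ell} therefore give
\[
m^+(s)m^-(s)\leq C\Lambda^{2\beta-2}\,m^+(\Lambda s)m^-(\Lambda s).
\]
In the situation of (c), provided that $L_0$ is at least the constant $L$ of Lemma~\ref{half}, they give
\[
m^\mp(s)\leq C\Lambda^{\beta-\gamma}\,m^\mp(\Lambda s).
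\]
Here $C$ depends only on $\beta$, and both exponents are negative. We first fix $\Lambda$ so that both factors are at most $1/2$. We then fix $L_0$ according to Lemmas~\ref{notboth} and~\ref{half}, and finally take $s$ large. This proves the claim.

Consider the bounded function
\[
\Psi(s)=\min\{m^+(s),L_1\}\,\min\{m^-(s),L_1\},
\]
which is positive for large $s$. We show that $\Psi(\Lambda s)\geq2\Psi(s)$ for all large $s$. If both $m^\pm(\Lambda s)\leq L_1$, this follows from (b). Otherwise we may assume that $m^+(\Lambda s)>L_1$. Then $m^-(\Lambda s)<L_0$ by (a), and $\Psi(\Lambda s)=L_1m^-(\Lambda s)$. If $m^+(s)\geq L_0$, then (c) gives $\Psi(\Lambda s)\geq2L_1m^-(s)\geq2\Psi(s)$. If $m^+(s)<L_0$, we use $m^-(\Lambda s)\geq m^-(s)/\Lambda$, which follows from \eqref{ell}, and get $\Psi(\Lambda s)\geq2L_0m^-(s)\geq2\Psi(s)$.

Thus $\Psi$ is unbounded, which is the desired contradiction. Hence $\Sigma$ is flat whenever $\Sigma\neq\Sigma'$, and by symmetry so is $\Sigma'$.
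\end{proof}

\section{Entire maximal surfaces and uniqueness of the foliation}

Entire maximal surfaces need not be complete \cite{AA}, so Theorem~\ref{CB} does not apply at once to the leaves of Corollary~\ref{maxfol}. Recall that a spacetime is \textit{b-complete} if every $C^1$ curve has an endpoint whenever its length, measured with the Euclidean norm of a parallel frame, is finite. This is the definition of a singularity-free spacetime adopted in \cite[Section 8.1]{HE}. It implies geodesic completeness, and it holds in $M\times\R_1$ when $M$ is complete. The following extends the two-dimensional case of the completeness theorem for maximal hypersurfaces in \cite{CY}.

\begin{proposition}\label{complete}
In a b-complete spacetime $V^3$ with non-negative curvature, every entire maximal surface is complete.
\end{proposition}

\begin{proof}
Suppose that $\Sigma$ is not complete. Let $l<\infty$ be the supremum of the radii of the relatively compact balls about a point of $\Sigma$. A limit of minimizing geodesics from that point gives a unit speed minimizing geodesic $c:[0,l)\to\Sigma$ with no endpoint in $\Sigma$. Put $\sigma=l-s$, where $s$ is the arclength. By \eqref{gauss} and the second variation formula, $\int\lambda^2\eta^2\leq\int\eta'^2$ along $c$ for every test function $\eta$. Take $\eta=\sqrt\sigma$ on $[\eps,l/2]$, decreasing linearly to zero at $\sigma=\eps/2$ and at $\sigma=l$. Using also the Cauchy-Schwarz inequality, we obtain
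\[
\int_\eps^{l/2}\lambda^2\sigma\,d\sigma\leq\frac14\log\frac1\eps+C,\qquad \int_\eps^{l/2}\lambda\,d\sigma\leq\frac12\log\frac1\eps+C .
\]
Take an orthonormal frame which is parallel along $c$ in $V$, and let $\theta$ be the hyperbolic angle between $N$ and the timelike vector of the frame. Then $|\theta'|\leq|Ac'|=\lambda$. The Euclidean norm of $c'$ in this frame is therefore at most $\sqrt2\cosh\theta\leq C\sigma^{-1/2}$, which is integrable. So $c$ has an endpoint in $V$. It lies in the closed set $\Sigma$, a contradiction.
\end{proof}

We can now give the non-parametric version of our Calabi-Bernstein theorem.

\begin{theorem}\label{unique}
Let $V^3$ be a b-complete, globally hyperbolic spacetime with non-negative curvature. Assume either that $G(X,X)>0$ for every timelike $X$, or that $V$ is not flat and obeys the dominant energy condition. Then distinct entire maximal surfaces of $V$ are disjoint. If, in addition, $V$ has non-compact Cauchy surfaces and no null line, then exactly one entire maximal surface passes through each point. These surfaces are complete and they foliate $V$.
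\end{theorem}

\begin{proof}
By Proposition~\ref{complete}, Theorem~\ref{CB} and Corollary~\ref{maxfol}, it is enough to rule out an entire surface $\Sigma$ which is complete, flat and totally geodesic. On such a surface $G(N,N)=0$ by \eqref{gauss}, which settles the first case.

In the second case the conservation theorem \cite[Section 4.3]{HE} gives $G=0$ on the domain of dependence $D(\Sigma)$. So $D(\Sigma)$ is a vacuum development of $\Sigma$, and it embeds in the maximal one \cite{CG}, which is $\Sigma\times\R_1$. The inverse of the embedding is the normal exponential map $\mathcal{E}$, and by completeness $\mathcal{E}$ is defined on all of $\Sigma\times\R$. Suppose that a future normal geodesic first leaves $D(\Sigma)$ at $p=\mathcal{E}(x,t)$. Then $p$ lies on the future Cauchy horizon, and the generator through $p$ is past inextendible because $\Sigma$ has no edge. This generator lies in the closure of $I^-(p)\cap I^+(\Sigma)$. That closure is contained in the image under $\mathcal{E}$ of the compact cone between $\Sigma$ and $(x,t)$, contradicting strong causality. The same holds to the past. Hence $D(\Sigma)$ is isometric to $\Sigma\times\R_1$. Being geodesically complete it is all of $V$, and so $V$ is flat, a contradiction.
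\end{proof}

If $M^2$ is complete and non-flat with $K_M\geq0$, then $M^2\times\R_1$ satisfies the second hypothesis. An entire maximal graph meets some slice, and so coincides with it. This recovers \cite[Corollary 4.4]{AA}. Our first example shows that Corollary~\ref{maxfol} and Theorem~\ref{CB} apply to a large class of spacetimes for which no symmetry is available.

\begin{example}
Let $\phi$ be any smooth function on $\R^{n+1}$ with positive definite Euclidean Hessian and $|D\phi|\leq1/2$. Let $V$ be $\R^{n+1}$ with the metric $g_0+d\phi^2$, where $g_0$ is the Lorentz-Minkowski metric. Its light cones lie inside those of $g_0$, so $V$ is globally hyperbolic. It is isometric to the convex timelike graph $z=\phi(X)$ in $\R^{n+1}_1\times\R$. By the Gauss equation it has non-negative curvature, and $\Ric>0$ on null vectors. Along a geodesic we have $\ddot z\geq0$ and $|\ddot X|\leq\ddot z/2$. Hence
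\[
|\dot X(s)-\dot X(0)|\leq\tfrac12|\dot z(s)-\dot z(0)|\leq\tfrac14\big(|\dot X(s)|+|\dot X(0)|\big),
\]
so that $\dot X$ is bounded and $V$ is geodesically complete. Every null geodesic then has conjugate points, and there is no null line. Therefore $V$ is foliated by entire maximal hypersurfaces.
\end{example}

The second example shows that the null leaves in Theorem~\ref{foliation} cannot be avoided, and that the existence statements in Corollary~\ref{maxfol} and Theorem~\ref{unique} fail in the presence of null lines.

\begin{example}\label{wave}
Let $V$ be $\R^3$ with the metric
\[
-2\,du\,dv-\Phi(x)\,du^2+dx^2,\qquad \Phi(x)=\sqrt{1+x^2}.
\]
Here $G=\Ric=\frac12\Phi''du^2$. So $V$ has non-negative curvature and obeys the dominant energy condition. It is globally hyperbolic because $\Phi$ is subquadratic \cite{FS}.

It is also b-complete. The null field $\xi=\partial_v$ is parallel, and along any curve a parallel frame is given by
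\[
\xi,\qquad \partial_x+a\xi,\qquad \partial_u+a\partial_x+\tfrac12(a^2-\Phi)\xi,\qquad\mbox{where } \dot a=-\tfrac12\Phi'\dot u .
\]
Suppose that the components of the velocity in this frame are integrable. Since $|\Phi'|\leq1$, we find successively that $u$, $a$, $x$ and $v$ have bounded variation. So the curve has an endpoint.

Nevertheless, $V$ contains no entire maximal surface. By Proposition~\ref{complete} and \eqref{gauss}, such a surface would be complete with $K\geq0$, and hence parabolic. We argue as in \cite{PRR}. The function $w=|\g{N}{\xi}|$ is positive and satisfies $|\nabla w|^2=\lambda^2w^2$. Since $\xi$ is a Killing field, \eqref{variation} gives $\Delta w=(2\lambda^2+\frac12\Phi''w^2)w$. Thus
\[
\Delta(1/w)=-\tfrac12\Phi''w<0,
\]
which is impossible for a positive function on a parabolic surface. In this spacetime the foliation of Theorem~\ref{foliation} has only null leaves, as does the foliation by the planes $u=\mathrm{constant}$.
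\end{example}

\end{document}
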